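\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\+#1{\mathcal{#1}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vbl}{\mathrm{vbl}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\eps}{\varepsilon}

\title[A Sharp Counting and Sampling Local Lemma]
{A Sharp Counting and Sampling Lov\'asz Local Lemma\\ for Moderate Width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
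We determine the optimal constant in the counting and sampling Lov\'asz Local
Lemma for constraint satisfaction problems (CSPs) of large degree and moderate
width. Let $p$ be the violation probability, $D$ the dependency degree and $k$
the width. For every $\delta>0$, $D\ge D_0(\delta)$ and $k\le D^{1/5}$, we give
a deterministic approximate counting algorithm and an approximate sampler under
\[
 pD^2\le(1-\delta)\,4\e^2 .
\]
Predicates and domains are arbitrary, and both algorithms take polynomial time
for fixed local parameters. Known hardness results exclude $\delta=0$ unless
$\mathbf{NP}=\mathbf{RP}$.

The best previous condition, $4\e p(D+1)^2\le1$, is due to Liu, Wang, Yin, Zhang
and Zhou and holds for all $k$ and $D$. Our constant is larger by a factor of
$16\e^3\approx321$. For $k$-SAT with even $k$, it locates the computational
threshold at dependency degree $(2\e+o(1))2^{k/2}$.
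\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A constraint satisfaction problem (CSP) asks for values of finitely many
variables that meet a list of local constraints. Suppose that a uniformly random
assignment violates each constraint with probability at most $p$, and that each
constraint shares variables with at most $D$ others. The Lov\'asz Local Lemma
(LLL)~\cite{EL75} then guarantees a solution when $\e p(D+1)\le1$.

Estimating the number of solutions, or drawing one at random, requires a
stronger hypothesis. The search for the right one began with Moitra~\cite{Moi19}
and with Guo, Jerrum and Liu~\cite{GJL19}. For general predicates the exponent of
$D$ fell to $7$~\cite{JPV21} and then to $5$~\cite{HWY22,HWY23}. For constraints
that forbid a single assignment over a large domain, it came close to
$2$~\cite{WY24}. Liu, Wang, Yin, Zhang and Zhou~\cite{LWYZZ26} settled the
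exponent by giving counting and sampling algorithms for all CSPs with
\begin{equation}\label{eq:old}
 4\e p(D+1)^2\le1 .
\end{equation}

The opposing bound comes from the hard-core model, through a reduction of
Bez\'akov\'a, Galanis, Goldberg, Guo and \v{S}tefankovi\v{c}~\cite{BGGGS19}
whose constants are worked out in~\cite[Appendix~A]{LWYZZ26}. Let $k$ be even.
Unless $\mathbf{NP}=\mathbf{RP}$, there is neither an FPRAS nor a
polynomial-time approximate sampler for monotone $k$-CNF formulas of dependency
degree at most
\begin{equation}\label{eq:hard}
 D=2\lfloor \e\,2^{k/2}\rfloor,\qquad\text{for which }pD^2<4\e^2 .
\end{equation}
For large $D$, the critical value of $pD^2$ therefore lies between
$1/(4\e)\approx0.092$ and $4\e^2\approx29.6$. Finding it is part of the first
open problem in~\cite{LWYZZ26}.
\begin{center}
\emph{At which value of $pD^2$ do approximate counting and sampling become
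intractable?}
\end{center}

\subsection{Our Results}

We show that the answer is $4\e^2$ when the degree is large and the width is at
most a small power of the degree.

Write a CSP formula as $\Phi=(V,\+Q,\+C)$. It has $n=|V|$ variables, assignment
space $\+Q=\prod_{v\in V}Q_v$, and $m=|\+C|$ constraints. A constraint $c$ is an
arbitrary predicate on a nonempty set $\vbl(c)\subseteq V$. The number of
solutions is $Z_\Phi$. The local parameters are:
\begin{itemize}
\item the \emph{domain size} $q=\max_v|Q_v|\ge2$;
\item the \emph{width} $k=\max_c|\vbl(c)|$;
\item the \emph{dependency degree} $D$, a given integer upper bound on the number
of other constraints that share a variable with any one constraint;
\item the \emph{violation probability} $p=\max_c\PP[\neg c]$, where $\PP$ is
uniform on $\+Q$.
\end{itemize}
As in~\cite{LWYZZ26}, scopes are given explicitly, and predicates are accessed
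through an oracle that evaluates a constraint on an assignment of its scope at
unit cost.

\begin{condition}[Sharp LLL condition]\label{cond:main}
For a fixed $\delta\in(0,1)$, the parameters of $\Phi$ satisfy
\[
 pD^2\le(1-\delta)\,4\e^2,\qquad k\le D^{1/5},\qquad D\ge D_0(\delta),
\]
where $D_0(\delta)$ is a sufficiently large constant depending only on $\delta$.
\end{condition}

\begin{theorem}[Deterministic approximate counting]\label{thm:count}
Given $\Phi$ satisfying Condition~\ref{cond:main} and $\eps\in(0,1)$, a number
$\widehat Z$ with $|\widehat Z-Z_\Phi|\le\eps Z_\Phi$ can be computed
deterministically in time $(nD/\eps)^{O_\delta(kD\log q)}$.
\end{theorem}

\begin{theorem}[Approximate sampling]\label{thm:sample}
Given $\Phi$ satisfying Condition~\ref{cond:main} and $\eps\in(0,1)$, a random
assignment within total variation distance $\eps$ of a uniform solution can be
generated in time $(nD/\eps)^{O_\delta(kD\log q)}$.
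\end{theorem}

The hard instances in~\eqref{eq:hard} have $k=O(\log D)$, and their degree is
arbitrarily large. Hence $4\e^2$ is optimal within the class covered by the
theorems. Since $D$ need only be an upper bound, the width hypothesis holds
whenever $p$ is small and $k\le p^{-1/10}$. This covers $k$-SAT and colorings of
$k$-uniform hypergraphs for large $k$. Taking $p=2^{-k}$ gives the following.

\begin{corollary}[The threshold for $k$-SAT]
For every $\gamma\in(0,1)$ and every sufficiently large $k$, the $k$-CNF formulas
of dependency degree at most $(2\e-\gamma)2^{k/2}$ admit an FPTAS and a
polynomial-time approximate sampler. For even $k$, those of dependency degree at
most $2\e\cdot2^{k/2}$ admit neither, unless $\mathbf{NP}=\mathbf{RP}$.
\end{corollary}

Our theorems do not subsume those of~\cite{LWYZZ26}, which also cover small $D$
and $k>D^{1/5}$. Our deterministic running time has the same form as theirs. We
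do not match their quadratic-time randomized counter or their near-linear-time
exact sampler.

\subsection{Technical Overview}

\subsubsection{The Constant $4\e^2$}
Let $r$ be the probability that a constraint $c$ is violated, given all the
others. Pin the variables of $c$ to a violating assignment $x$, and insert the
neighbors of $c$ one at a time. Informally,
\[
 r\approx\sum_x\PP[x]\,\e^{-d(x)},\qquad d(x)=\sum_i r_i(x),
\]
where $r_i(x)$ is the marginal of the $i$th pinned neighbor. In the coordinates
$\sqrt r$, one step multiplies squared errors by at most
$\max_d d\e^{-d}=1/\e$ and then applies a linear operator. If a neighbor of $c$
meets $s$ of its siblings, it has only about $D-s$ neighbors left for the next
step. This bounds the growth rate of the operator by about
$\max_s\sqrt{ps(D-s)}=\sqrt p\,D/2$. The recursion thus contracts when
$\sqrt p\,D/2<\e$.

\subsubsection{The Pinning Expansion}
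Pinned constraints stay in the instance. Their violation probabilities can be
large, and they accumulate along the recursion, so the local lemma may stop
applying. We work within a class of \emph{tame} states, where it does apply.
After each pinning, a signed expansion returns to this class by revealing some
variables and deleting some constraints. An amortized analysis shows that the
negative terms are a small perturbation, although $pD^2$ is not small.

\subsubsection{Counting and Sampling}
We prove correlation decay in a robust form: every approximate solution of the
truncated recursion is accurate at the root. Solving the recursion gives the
counting algorithm. Marginals tilted by a function that is nearly invariant under
local resampling form another approximate solution, and this gives the sampler.

\subsection{Related Work}

\subsubsection{Counting and Sampling in the Local Lemma Regime}
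Inserting constraints one at a time is the approach of Wang and Yin~\cite{WY24}.
The negative branches of our expansion are a sequential form of the $2$-tree
inclusion--exclusion of~\cite{LWYZZ26}. Thresholds on conditional violation
probabilities go back to Beck~\cite{Bec91} and are used for counting and sampling
in~\cite{JPV21,HWY22,HWY23}.

Achlioptas~\cite{Ach26} and Jain, Mizgerd and Pham~\cite{JMP26} gave samplers and
asymmetric criteria based on~\cite{LWYZZ26}. Neither improves the leading
constant of~\eqref{eq:old} in terms of $D$. The Markov chain in
Section~\ref{sec:sample}, and the use of its Dirichlet form, are taken from the
bounded-degree warm-up in~\cite{JMP26}.

\subsubsection{The Hard-Core Model and Repulsive Gases}
The informal recursion above is modeled on that of Weitz~\cite{Wei06}. Separating
a Cauchy--Schwarz contraction from a growth rate is the connective-constant
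method of Sinclair, Srivastava, \v{S}tefankovi\v{c} and Yin~\cite{SSSY17}. We use
the square-root form of it that Michelen and Perkins~\cite{MP21} developed for
repulsive pair potentials. Those works concern pair interactions. The new
ingredients here are the pinning expansion and the growth bound for arbitrary
predicates (Lemma~\ref{lem:growth}).

\section{Preliminaries and Notation}

\subsection{Partial Assignments}
A constraint, or a set of constraints, also stands for the event that it is
satisfied. A partial assignment $\sigma$ stands for the event that the uniform
assignment $X$ extends it. We write $\PP_\sigma$ and $\EE_\sigma$ for
conditioning on this event.

Relative to $\sigma$, a variable is \emph{free} if it is unassigned. A constraint
is \emph{fresh} if all its variables are free, and \emph{pinned} otherwise. Two
distinct constraints are \emph{adjacent}, or \emph{neighbors}, if they share a
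free variable.

\subsection{Lov\'asz Local Lemma}

\begin{theorem}[{\cite{EL75} and \cite[Theorem~2.1]{HSS11}}]\label{thm:lll}
Let $\+F$ be a set of constraints on a product space. Suppose that
$x\in(0,1)^{\+F}$ satisfies $\PP[\neg c]\le x_c\prod_b(1-x_b)$ for every
$c\in\+F$, where $b$ ranges over the neighbors of $c$ in $\+F$. Then
$\PP[\+F]>0$. Moreover, every event $A$ determined by a set $W$ of variables
satisfies
\[
 \PP[A\mid\+F]\le\PP[A]\prod_{b\in\+F:\ \vbl(b)\cap W\ne\emptyset}(1-x_b)^{-1}.
\]
\end{theorem}

\subsection{Choice of Parameters}
Assume Condition~\ref{cond:main} throughout. We may take $\delta\le1/2$ rational.
We replace $p$ by $\max\{p,D^{-2}\}$, which preserves the condition and gives
$1\le pD^2<30$. Let $\Lambda$ be an integer that is sufficiently large in terms
of $\delta$, and set
\[
 \theta=\frac{\delta}{10^4},\quad \beta=\frac{1+\delta/4}{\e},\quad
 \lambda=\Lambda^2,\quad K=\lceil\e^{4\lambda}\rceil,\quad
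 \Delta=2kK^4,\quad \tau=\frac{K\Delta}{D},\quad \eta=\frac1{K\Delta}.
\]
The constant $D_0$ is chosen last. Constants in $O(\cdot)$ may depend on $\delta$
but not on $\Lambda$. The notation $o(\cdot)$ refers to $D\to\infty$ with
$\delta$ and $\Lambda$ fixed, uniformly over instances. We have
\begin{equation}\label{eq:scales}
 \Delta^2\tau=o(\eta),\qquad \eta\tau=1/D\le Dp\le K^2/D\le\tau .
\end{equation}
The first relation is where the hypothesis $k\le D^{1/5}$ enters.

\section{Pinning Expansion}

\subsection{Constraint Marginals in Tame States}

\begin{definition}[Tame state]
A \emph{state} $S=(\+F,\sigma)$ consists of a linearly ordered set
$\+F\subseteq\+C$ and a partial assignment $\sigma$. It is \emph{tame} if, within
$\+F$,
\begin{enumerate}[label=(T\arabic*)]
\item every pinned constraint $c$ has $\PP_\sigma[\neg c]\le\tau$;
\item every free variable lies in at most $2K^4$ pinned constraints;
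\item every fresh constraint has at most $K$ pinned neighbors.
\end{enumerate}
A \emph{query} is a pair $(S,c)$ with $S$ tame and $c\in\+F$.
\end{definition}

Deleting constraints preserves tameness. By (T2), every constraint has at most
$\Delta$ pinned neighbors. For a query $(S,c)$, let $A(S,c)$ be the event that
$c$ is violated and all its pinned neighbors in $\+F$ are satisfied. Define
\[
 r=\PP_\sigma[\neg c\mid\+F\setminus\{c\}],\qquad u=\PP_\sigma[A(S,c)],\qquad
 \bar u=\begin{cases}p&\text{if $c$ is fresh},\\
 u+Dp&\text{if $c$ is pinned}.\end{cases}
\]
We write $r(S,c)$, and so on, when the query must be named. By~\eqref{eq:scales},
\begin{equation}\label{eq:ubar}
 \max\{u,\ p,\ \eta\,\PP_\sigma[\neg c]\}\le\bar u .
\end{equation}

\begin{lemma}[Marginal bounds]\label{lem:apriori}
Let $S=(\+F,\sigma)$ be tame. Then $\PP_\sigma[\+F]>0$. If $\+F'\subseteq\+F$ and
the event $A$ is determined by the variables of at most $\Delta+1$ members of
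$\+F$, then $\PP_\sigma[A\mid\+F']\le1.1\,\PP_\sigma[A]$. Every query satisfies
$u-3Dp\le r\le1.5u$.
\end{lemma}
\begin{proof}
Put $x_b=2p$ for fresh $b$ and $x_b=2\tau$ for pinned $b$. The sum of $x_b$ over
any $\Delta+1$ constraints and their neighbors is $O(\Delta^2\tau)=o(1)$.
Theorem~\ref{thm:lll} gives the first two claims.

Let $\+O$ be the set of pinned neighbors of $c$. Let $\+H$ consist of the other
members of $\+F\setminus\{c\}$ adjacent to $\+O\cup\{c\}$, and let $\+F'$ be the
rest of $\+F\setminus\{c\}$. The event $A=A(S,c)$ is independent of $\+F'$, and
\[
 r=\PP_\sigma[A\wedge\+H\mid\+F']\,\big/\,\PP_\sigma[\+O\wedge\+H\mid\+F'].
\]
The denominator is $1-o(1)$ by a union bound. The numerator is at most $u$ and at
least $u-1.1\sum_{b\in\+H}\PP_\sigma[\neg c\wedge\neg b]$. The fresh neighbors of
$c$ contribute at most $Dp$ to this sum. All other $b\in\+H$ are independent of
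$c$ and contribute $O(\Delta^2\tau^2)=o(Dp)$.
\end{proof}

\subsection{The Expansion Tree}\label{sec:tree}

Fix a query $(S,c_0)$ with $S=(\+F,\sigma)$. A node $\kappa$ of its
\emph{expansion tree} carries:
\begin{itemize}
\item a partial assignment $\pi$ extending $\sigma$;
\item a set $\+U\subseteq\+F$ of \emph{untouched} constraints, ordered as in
$\+F$, on whose variables $\pi$ assigns nothing beyond $\sigma$;
\item a set $\+N$ of \emph{new} constraints, fresh under $\sigma$ and pinned
under $\pi$, with a subset $\+M\subseteq\+N$ of \emph{marked} ones;
\item a stack of \emph{batches}, each a set of constraints pinned under $\sigma$.
\end{itemize}
At a node, the words fresh, pinned and neighbor refer to $\pi$. For members of
$\+U$ they mean the same under $\sigma$. A constraint loses its mark whenever one
of its variables is assigned.

To \emph{violate} a constraint $b$ that has just left $\+U$, create one child for
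each violating assignment of its free variables. In that child the neighbors of
$b$ leave $\+U$. The fresh ones join $\+N$, and the pinned ones are pushed onto
the stack as one batch, even if it is empty.

The root $\kappa_0$ has $\pi=\sigma$, $\+U=\+F\setminus\{c_0\}$ and nothing else.
Its children are obtained by violating $c_0$, and they are \emph{positive}. At
any other node, the first applicable rule below specifies a \emph{list}
$b_1,\dots,b_j$ of members of $\+U$ and an \emph{action}. Ties are broken by
fixed orders on $V$ and $\+C$.
\begin{enumerate}[label=(R\arabic*)]
\item \emph{The stack is nonempty.} List the members of $\+U$ adjacent to the top
batch. Action: assign the free variables of this batch in every way that
satisfies it, and pop it.
\item \emph{Some $b\in\+U$ is fresh with more than $K$ pinned neighbors in
$\+U\cup\+N$, or pinned with at least $K^4$ neighbors in $\+N$.} List $b$ alone.
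The action does nothing.
\item \emph{A free variable lies in at least $K^4$ members of $\+N$.} The list is
empty. Action: assign this variable in every way.
\item \emph{Some $c\in\+N$ has $\PP_\pi[\neg c]>\tau$.} List its neighbors in
$\+U$. Action: assign its free variables in every way that satisfies it.
\item \emph{For some $c\in\+N\setminus\+M$, with $\PP_\pi$-probability more than
$K/D$, $c$ is violated while all its pinned neighbors in $\+U\cup\+M$ are
satisfied.} List its fresh neighbors in $\+U$. Action: mark $c$.
\end{enumerate}
The \emph{positive} children are obtained by deleting the whole list from $\+U$
and performing the action. For each $i\le j$, \emph{negative} children are
obtained by deleting $b_1,\dots,b_i$ from $\+U$ and violating $b_i$. A nonroot
node at which no rule applies is \emph{terminal}.

The variable in (R3) lies in no member of $\+U$, since (R2) does not apply. Hence
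every rule leaves the remaining members of $\+U$ untouched. The tree is finite,
because an edge that neither shrinks $\+U$ nor assigns a variable only pops a
batch or adds a mark.

Along an edge, let constraints leave $\+U$ one at a time, listed ones first. The
departure of $b$ from the current set $\+U^*$ defines the \emph{removal query}
$((\+U^*,\sigma),b)$. At a terminal node, order $\+N$ as $a_1,a_2,\dots$,
starting with $\+M$ in the order in which the current marks were placed. The
\emph{insertion queries} are $(S_i,a_i)$, where $S_i$ has assignment $\pi$ and
consists of $\+U$ followed by $a_1,\dots,a_i$.

Let $\+E(\kappa)$ be the event that $X$ extends $\pi$ and satisfies $\+U$, $\+N$
and all batches. At the root, require also that $X$ violates $c_0$. Put
\[
 y(\kappa)=\PP_\pi[\+E(\kappa)]/\PP_\sigma[\+U],\qquad\text{so that }
 y(\kappa_0)=r(S,c_0).
\]

\begin{lemma}[Structure of the nodes]\label{lem:structure}
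At every node, each free variable of a marked constraint lies in fewer than $K^4$
members of $\+N$ and in no fresh member of $\+U$. Moreover
$y(\kappa)\le\e^{-K|\+M|/(2D)}$. At a terminal node, all the states $S_i$ are
tame, and
\[
 U(\kappa):=\sum_iu(S_i,a_i)\ge K|\+M|/D .
\]
\end{lemma}
\begin{proof}
The first claim holds when the mark is placed, because (R3) does not apply and
the fresh neighbors have just been deleted. It persists because only fresh
members of $\+U$ can join $\+N$.

By (T3) for $S$, a free variable of a new constraint lies in at most $K$ pinned
members of $\+U$. A marked constraint had $\PP_\pi[\neg c]\le\tau$ when it was
marked, and it has not changed since. With the first claim, this shows that
$(\+U\cup\+M,\pi)$ is tame. At a terminal node, $(\+U\cup\+N,\pi)$ is tame in the
same way, since (R2)--(R4) do not apply.

Insert the members of $\+M$ into $\+U$ in the order of their marks. When $c$ is
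inserted, its pinned neighbors are among those considered in (R5) when $c$ was
marked. No variable of $c$ or of these neighbors has been assigned since. Thus
this query has $u>K/D$, and $r\ge K/(2D)$ by Lemma~\ref{lem:apriori}. Both
remaining bounds follow, since $y(\kappa)\le\PP_\pi[\+M\mid\+U]$.
\end{proof}

\begin{lemma}[Recursion through the pinning expansion]\label{lem:recursion}
For a child $\kappa'$ of $\kappa$, with assignment $\pi'$, let $\rho(\kappa')$ be
the product of $(1-r)^{-1}$ over the removal queries on the edge to $\kappa'$.
Then
\begin{align}
 y(\kappa)&=\sum_{\kappa'}\sgn(\kappa')\,\PP_\pi[\pi']\,\rho(\kappa')\,y(\kappa')
 &&\text{if $\kappa$ is not terminal},\label{eq:rec1}\\
 y(\kappa)&=\prod_i\bigl(1-r(S_i,a_i)\bigr)
 &&\text{if $\kappa$ is terminal}.\label{eq:rec2}
\end{align}
\end{lemma}
\begin{proof}
Splitting by the last violated member of the list gives
\[
 \one_{b_1\wedge\dots\wedge b_j}
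 =1-\sum_i\one_{\neg b_i\wedge b_{i+1}\wedge\dots\wedge b_j}.
\]
Partitioning each term by the values of the assigned variables yields the
pointwise identity
\begin{equation}\label{eq:pointwise}
 \one_{\+E(\kappa)}=\sum_{\kappa'}\sgn(\kappa')\,\one_{\+E(\kappa')},
\end{equation}
which also holds at the root. The product $\rho(\kappa')$ telescopes to
$\PP_\sigma[\+U']/\PP_\sigma[\+U]$, where $\+U'$ is the untouched set of
$\kappa'$. This proves~\eqref{eq:rec1}. The product in~\eqref{eq:rec2} telescopes
to $\PP_\pi[\+U\wedge\+N]/\PP_\pi[\+U]$, and $\PP_\pi[\+U]=\PP_\sigma[\+U]$.
\end{proof}

\subsection{A Potential for Accumulated Constraints}

For a pinned constraint $c$ of a tame state $S$, let $\tilde u(S,c)$ be the
probability that $c$ is violated and all its \emph{earlier} pinned neighbors are
satisfied. Call $c$ \emph{exposed} if it has a fresh neighbor, and let $\+X(S)$
be the set of exposed constraints. Let $J(S)$ count the adjacent pairs made of a
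fresh and a pinned constraint. For a set $\+X$ of pinned constraints, define
\[
 \Xi_{\+X}(S)=\sum_{c\in\+X\cap\+F}\bigl(\tilde u(S,c)-K/D\bigr)_+,\qquad
 \Psi(S)=\exp\bigl(\theta J(S)/D^2+\sqrt K\,\Xi_{\+X(S)}(S)\bigr)\ge1 .
\]

\begin{lemma}\label{lem:excess}
Deleting a fresh constraint from a tame state leaves $\Xi_{\+X}$ unchanged.
Deleting a pinned constraint $b$ increases it by at most $2\tau$. If $b\in\+X$,
the change is at most $2K/D-u(S,b)$.
\end{lemma}
\begin{proof}
The first claim is clear. Let $b$ be pinned. Let $Y$ count the later pinned
neighbors $c$ of $b$ such that $c$ is violated and $b$ is its only violated
earlier pinned neighbor. Deleting $b$ raises the other values $\tilde u$ by
$\EE_\sigma Y$ in total.

Let $Y'$ count the unordered nonadjacent pairs of violated pinned neighbors of
$b$, so $\EE_\sigma Y'\le\Delta^2\tau^2/2$. The constraints counted by $Y$ are
pairwise nonadjacent. Hence $Y\le2Y'$ if $Y'\ge1$, and $Y\le1$ if $Y'=0$. Suppose
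that $Y'=0$ and $c$ is counted. A violated pinned neighbor of $b$ preceding $b$
would be an earlier neighbor of $c$, so there is none. Thus the event defining
$\tilde u(S,b)$ occurs, while its subevent $A(S,b)$ does not. Therefore
\[
 \EE_\sigma Y\le\tilde u(S,b)-u(S,b)+\Delta^2\tau^2
 \le\tilde u(S,b)-u(S,b)+1/D\le2\tau .
\]
If $b\in\+X$, its own term also disappears, and that term is at least
$\tilde u(S,b)-K/D$.
\end{proof}

Return to the expansion tree of $(S,c_0)$. At a node $\kappa$, let $J(\kappa)$
count the adjacent fresh--pinned pairs in $\+U\cup\+N$, and let
$\Xi(\kappa)=\Xi_{\+X(S)}(\+U,\sigma)$. Put
\[
 \Psi(\kappa)=\exp\bigl(\theta J(\kappa)/D^2+\sqrt K\,\Xi(\kappa)\bigr),\qquad
 \Pi(\kappa)=\Psi(\kappa)\,\e^{-K|\+M|/(2D)} .
\]
The \emph{charge} of a removal query is $p$ if its constraint is fresh and
$u+K^2/D$ if it is pinned. In both cases the charge is at least $\bar u$.

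\begin{lemma}[Changes along an edge]\label{lem:edge}
Along any edge from a node $\kappa$, the total charge is $o(\eta)$, the quantity
$\sqrt K\,\Xi$ rises by at most $o(1)$, and $K|\+M|/D$ falls by at most $o(1)$.
Each removal query on the edge has a state $S'$ with $\Psi(S')\le2\Psi(\kappa)$.
Also $\Psi(\kappa_0)\le(1+o(1))\Psi(S)$, and $\Psi(S_i)\le\Psi(\kappa)$ at a
terminal node $\kappa$.
\end{lemma}
\begin{proof}
A batch has at most $\Delta$ members. So an edge removes $O(\Delta^2)$ pinned and
$O(\Delta D)$ fresh constraints, and assigns at most $k\Delta$ variables. By
Lemma~\ref{lem:structure} it destroys at most $\Delta^2$ marks. Deleting
constraints never makes a constraint exposed. All claims but the last now follow
from~\eqref{eq:scales} and Lemma~\ref{lem:excess}.

In $S_i$, marked constraints are not exposed. The other new constraints have
$\tilde u\le K/D$, because (R5) does not apply. An exposed member of $\+U$ lies
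in $\+X(S)$ and has the same $\tilde u$ as in $(\+U,\sigma)$. Finally
$J(S_i)\le J(\kappa)$.
\end{proof}

\subsection{A Tail Bound for the Expansion}

The \emph{size} $s(\kappa)$ is the total charge on the path from the root to
$\kappa$, plus the number of negative edges on that path. Let $\chi(\kappa)$ be
the total charge for deleting the list at $\kappa$. Put
\[
 w(\kappa)=\PP_\sigma[\pi],\qquad
 \omega(\kappa)=w(\kappa)\,\e^{\lambda s(\kappa)}\,\Pi(\kappa).
\]
Let $\alpha(\kappa)=\PP_\pi[\text{top batch}]+\eta$ if $\kappa$ was created by
violating a constraint, and $\alpha(\kappa)=1$ otherwise. Thus $\alpha\ge\eta$
everywhere, and $\alpha=1$ at terminal nodes.

A \emph{truncation} is a subtree in which the root and some other nonterminal
nodes are \emph{expanded}, meaning that they keep all their children, while the
remaining nodes keep none.

\begin{lemma}[Tail bound]\label{lem:tail}
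In every truncation,
\[
 \lambda\sum_{\kappa\ne\kappa_0\ \mathrm{expanded}}\chi(\kappa)\omega(\kappa)
 +\sum_{\kappa\ \mathrm{unexpanded}}\alpha(\kappa)\omega(\kappa)
 =O\bigl(\bar u(S,c_0)\Psi(S)\bigr).
\]
\end{lemma}
\begin{proof}
Let $h$ be the height of the stack. Let $J'$ count the adjacent pairs made of a
pinned member of $\+U$ and a member of $\+N$. Put $H=2^h\e^{J'/(KD)}\ge1$.

Violating a constraint $b$ raises $h$ by $1$, $J$ by at most $D^2$, and $J'$ by
at most $KD$, the last by (T3). No other operation raises them. By
\eqref{eq:ubar}, the resulting children satisfy
\begin{equation}\label{eq:violate}
 \sum_{\kappa'}\PP_\pi[\pi']\,\alpha(\kappa')=u+\eta\,\PP_\sigma[\neg b]\le2\bar u .
\end{equation}
Here $u$ and $\bar u$ belong to the removal query of $b$, or to $(S,c_0)$ at the
root. With Lemma~\ref{lem:edge}, the sum of $\alpha H\omega$ over the children of
the root is therefore $O(\bar u(S,c_0)\Psi(S))$. By telescoping, it suffices to
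prove that every nonterminal $\kappa\ne\kappa_0$ satisfies
\begin{equation}\label{eq:onestep}
 \lambda\chi(\kappa)\omega(\kappa)+\sum_{\kappa'}(\alpha H\omega)(\kappa')
 \le(\alpha H\omega)(\kappa).
\end{equation}
We measure all terms in units of $H(\kappa)\omega(\kappa)$ and write
$\chi=\chi(\kappa)$. By~\eqref{eq:violate} and Lemma~\ref{lem:edge}, the first
term and the negative children together contribute $O(\e^\lambda)\chi$.

\emph{Rule (R1).} The positive children pop a batch, so they contribute at most
$\frac23\PP_\pi[\text{top batch}]$. Since $O(\e^\lambda)\chi=o(\eta)$,
inequality~\eqref{eq:onestep} holds for either form of $\alpha(\kappa)$.

\emph{Rules (R2)--(R5).} The stack is empty, so $\alpha(\kappa)=1$. Suppose that
the list has $j_0$ fresh and $j_1$ pinned members. Write $\chi=\chi_0+\chi_1$,
where $\chi_0=j_0p+j_1K^2/D$ and $\chi_1$ is the sum of $u$ over the pinned
members. Each of these is adjacent to a new constraint, so it lies in $\+X(S)$.
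By Lemma~\ref{lem:excess}, deleting the list changes $\sqrt K\,\Xi$ by at most
\begin{equation}\label{eq:xichange}
 2K^{3/2}j_1/D-\sqrt K\chi_1\le\chi_0-\sqrt K\chi_1 .
\end{equation}
The positive children thus contribute at most
$(1-\gamma)\exp(\lambda\chi+\chi_0-\sqrt K\chi_1)$, with $\gamma$ as follows.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|l|l|l}
rule & source of the gain & $\gamma$ & bound on $\chi_0$\\\hline
(R2), $b$ fresh & $J$ falls by more than $K$ & $\theta K/(2D^2)$ & $30/D^2$\\
(R2), $b$ pinned & $J'$ falls by at least $K^4$ & $K^3/(2D)$ & $K^2/D$\\
(R3) & none is needed & $0$ & $0$\\
(R4) & violating assignments are omitted & $\tau/2\ge K^5/D$ & $2K^3/D$\\
(R5) & one mark is added & $K/(4D)$ & $30/D$
\end{tabular}
\end{center}
In (R3) no mark is lost, by Lemma~\ref{lem:structure}. In (R4) we have $j_1\le K$
by (T3), and at most $kK^4=\Delta/2$ marks are lost. The factor there is at most
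$(1-\tau)\e^{\tau/4}\le1-\tau/2$.

Since $\gamma$ and all terms in the exponent are $o(1)$, the left side
of~\eqref{eq:onestep} is at most
\[
 1-\gamma+O(\e^\lambda)(\chi_0+\chi_1)-\tfrac12\sqrt K\chi_1 .
\]
In every row $\gamma\ge\theta K\chi_0/120$, and $\sqrt K\ge\e^{2\lambda}$. The
expression is therefore at most $1$ for large $\Lambda$.
\end{proof}

\section{Correlation Decay for the Pinning Expansion}

\subsection{The Truncated Recursion}

Let $\+F\subseteq\+C$ and $c\in\+F$. The state $(\+F,\emptyset)$ is tame and has
$\Psi=1$. For an integer $L\ge1$, the \emph{computation tree} starts from the
\emph{top query} $((\+F,\emptyset),c)$, at depth $0$.

A query of depth $t\le L$ receives a truncation of its expansion tree, in which a
node $\kappa$ has depth $t+1+s(\kappa)$. We expand the root and all nonterminal
nodes of depth at most $L$. To each expanded node we attach the removal queries
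on its outgoing edges. To each terminal node of depth at most $L$ we attach its
insertion queries. An attached query has the depth of its node and is treated
recursively. Queries and nonroot nodes of depth greater than $L$ form the
\emph{boundary}. Let $N_L$ be the total number of queries and nodes, and put
\[
 \zeta=p\,\e^{-4(L+2)}/(\Lambda N_L).
\]

\begin{definition}[Approximate solution]\label{def:approx}
An \emph{approximate solution} assigns a number $\hat r$ to each query and a
number $\hat y$ to each nonroot node, subject to the following.
\begin{enumerate}
\item Each $\hat r$ lies in the interval $I=[\max\{0,\,0.9u-3Dp\},\,2u]$ of its
query.
\item At each boundary node, $0\le\hat y\le2\e^{-K|\+M|/(2D)}$.
\item At each other nonroot node, $\hat y$ is within $\zeta$ of the right side
of~\eqref{eq:rec1} or~\eqref{eq:rec2}, evaluated at the numbers $\hat r,\hat y$.
\item At each query off the boundary, let $r^*$ be the right side
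of~\eqref{eq:rec1} at its root, evaluated in the same way. Then $\hat r$ is
within $\zeta$ of the point of $I$ nearest to $r^*$.
\end{enumerate}
\end{definition}

The true marginal $r$ lies in $I$ by Lemma~\ref{lem:apriori}.

\begin{lemma}[Correlation decay]\label{lem:decay}
Every approximate solution satisfies $|\hat r-r|\le\e^{-\theta L}$ at the top
query.
\end{lemma}

The proof occupies the rest of this section.

\subsection{The Growth Rate}

Consider pairs $(W,\+B)$, where $W\subseteq V$ and $\+B\subseteq\+C$ is a set of
at most $D$ constraints whose scopes all meet $W$. For $a\in\+B$, let $\+B_a^W$
be the set of constraints whose scopes meet $\vbl(a)$ and avoid $W$. Norms are
taken in $L^2(\PP)$.

\begin{lemma}[Growth bound]\label{lem:growth}
There are functions $G_{W,\+B}\ge0$, each depending only on the variables of $W$
that occur in $\+B$, such that
\begin{equation}\label{eq:G}
 G_{W,\+B}=\min\Bigl\{\Lambda,\ \sum_{a\in\+B}\EE[F_a^W\mid X_W]\Bigr\},\qquad
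 F_a^W=\one_{\neg a}\bigl(16+\beta\,G_{\vbl(a),\+B_a^W}\bigr),
\end{equation}
and $\|G_{W,\+B}\|\le C\sqrt{\Lambda p|\+B|}$ with $C=20/\delta$. Moreover, for
any two such pairs with $W'\subseteq W$ and $\+B\subseteq\+B'$,
\begin{equation}\label{eq:mono}
 \EE[G_{W,\+B}\mid X_{W'}]\le G_{W',\+B'} .
\end{equation}
\end{lemma}
\begin{proof}
Iterate~\eqref{eq:G} from the zero functions. The iterates increase, are bounded,
and depend only on the stated variables, so they converge to a solution. It
suffices to check that one iteration preserves the norm bound.

Fix $(W,\+B)$ and put $z=\sqrt{\Lambda p|\+B|}\le1$. Write
$G_a=G_{\vbl(a),\+B_a^W}$ for the previous iterate and
$f_a=\EE[\one_{\neg a}G_a\mid X_W]$. The next iterate is at most
\[
 \min\Bigl\{\Lambda,\ 16\sum_a\PP[\neg a\mid X_W]\Bigr\}+\beta\sum_af_a .
\]
The first term has norm at most $4z$, because $\min\{\Lambda,x\}^2\le\Lambda x$.

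The function $G_a$ is independent of $X_W$. Conditional Cauchy--Schwarz gives
$f_a^2\le\PP[\neg a\mid X_W]\,\|G_a\|^2$, and hence
$\|f_a\|^2\le C^2\Lambda p^2|\+B_a^W|$. Let $n_a$ count the members of $\+B$
whose scopes meet $\vbl(a)$, including $a$. Since $\+B$ and $\+B_a^W$ are
disjoint, $n_a+|\+B_a^W|\le D+1$, and so
\[
 n_a|\+B_a^W|\le(D+1)^2/4 .
\]
Each $f_a$ depends only on $\vbl(a)$. Therefore
\[
 \mathrm{Var}\Bigl(\sum_af_a\Bigr)\le\sum_an_a\|f_a\|^2
 \le C^2z^2\,\frac{p(D+1)^2}{4},\qquad
 \EE\sum_af_a\le\Lambda p|\+B|\le z .
\]
By Condition~\ref{cond:main},
\[
 \beta\sqrt p\,(D+1)/2\le(1+\delta/4)(1-\delta/2)(1+1/D)\le1-\delta/4 .
\]
The next iterate thus has norm at most $5z+(1-\delta/4)Cz=Cz$.

By~\eqref{eq:G}, $G_{W,\+B}$ increases with $\+B$. Since
$\+B_a^W\subseteq\+B_a^{W'}$, this gives $F_a^W\le F_a^{W'}$. Jensen's inequality
for $\min\{\Lambda,\cdot\}$ now yields~\eqref{eq:mono}.
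\end{proof}

For a query $(S,c)$, let $W(S,c)$ be the union of the scopes of $c$ and its
pinned neighbors, and let $\+B(S,c)$ be the set of its fresh neighbors. If $c$ is
pinned, define
\[
 g(S,c)=Dp+\EE_\sigma\bigl[\one_{A(S,c)}\bigl(16+\beta\,G_{W(S,c),\+B(S,c)}\bigr)\bigr].
\]
This $G$ depends only on free variables. Cauchy--Schwarz and
$\sqrt{uDp}\le\bar u$ give
\begin{equation}\label{eq:g}
 \bar u\le Dp+16u\le g=O(\sqrt\Lambda)\,\bar u .
\end{equation}

\subsection{Regular Terminal Nodes}

Fix a query $(S,c_0)$. In this subsection $r,u,\bar u,A,W,\+B$ refer to it. Call
a terminal node \emph{regular} if $s(\kappa)\le\theta^2$ and
$U(\kappa)\le\Lambda^{1/3}$. For such a node put $g(\kappa)=\sum_ig(S_i,a_i)$.

\begin{lemma}\label{lem:regular}
Every regular node has $\+N=\+B$, $\Psi(\kappa)\le\e^{2\theta}\Psi(S)$ and
$g(\kappa)\le\Lambda$. With sums over the regular nodes,
\[
 \sum w(\kappa)\le u,\qquad \sum w(\kappa)y(\kappa)\le r+3\theta^2\bar u .
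\]
If $c_0$ is pinned, then also $\beta\sum w(\kappa)g(\kappa)\le g(S,c_0)$.
\end{lemma}
\begin{proof}
The path to a regular node has no negative edge, so $\+N=\+B$. Its first two
edges violate $c_0$ and apply (R1). They assign exactly the free variables of
$W$, in such a way that $A$ holds. All later edges use (R2)--(R5). Distinct
regular nodes have incompatible assignments, so $\sum w\le u$.

Along the path, $J$ rises by at most $D^2$. By Lemma~\ref{lem:edge}
and~\eqref{eq:xichange}, $\sqrt K\,\Xi$ rises by at most $\theta^2+o(1)$. This
bounds $\Psi(\kappa)$. By~\eqref{eq:g},
$g(\kappa)=O(\sqrt\Lambda)(\Lambda^{1/3}+30)\le\Lambda$.

\emph{The sum of $wy$.}
Call a nonroot node \emph{central} if it is a proper ancestor of a regular node.
Apply~\eqref{eq:rec1} at the root and at all central nodes. Discard the positive
children that are neither central nor regular, as their contributions are
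nonnegative. In each remaining term, the product of the factors $\rho$ lies in
$[1,1.1]$.

Consider the negative children of a central node that violate a given $b_i$. Let
$\+U'$ be their untouched set and $(S',b_i)$ the removal query of $b_i$. Keeping
only the top batch in $\+E(\kappa')$, Lemma~\ref{lem:apriori} gives
\[
 \sum_{\kappa'}\PP_\pi[\pi']\,y(\kappa')\le\PP_\sigma[A(S',b_i)\mid\+U']
 \le1.1\,u(S',b_i).
\]
Hence $r\ge\sum_{\text{regular}}wy-2\sum_{\text{central}}w\chi$. The children of
the root contribute $\PP_\sigma[\neg c_0]\cdot o(\eta)=o(\bar u)$ to the last sum.
The other central nodes contribute at most $\theta^2u$. Indeed, their assignments
imply $A$, and those compatible with a given $X$ lie on one path, along which
$\sum\chi\le\theta^2$.

\emph{The sum of $wg$.}
Let $(S_i,a)$ be an insertion query of a regular node. Since $\pi$ assigns all of
$W$, we have $\+B(S_i,a)\subseteq\+B_a^W$. Bound $\one_{A(S_i,a)}$ by
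$\one_{\neg a}$, and apply~\eqref{eq:mono} with $W'=\vbl(a)$. This is valid under
$\PP_\pi$, because the function $G$ in $g(S_i,a)$ depends only on free variables.
We obtain $g(S_i,a)\le Dp+\EE_\pi[F_a^W]$, and therefore
\[
 g(\kappa)\le30+\min\Bigl\{\Lambda,\ \sum_{a\in\+B}\EE_\pi[F_a^W]\Bigr\}.
\]
Sum first over the regular nodes with a given value of $X_W$, using Jensen's
inequality. Each $F_a^W$ depends only on $\vbl(a)$, which $\sigma$ leaves free.
By~\eqref{eq:G}, $\sum wg\le30u+\EE_\sigma[\one_AG_{W,\+B}]$. The claim follows
from $30\beta\le16$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:decay} (Correlation Decay)}

Put $\xi_t=D\e^{\theta(t-L)}$. For a query, let $\phi(z)=\sqrt{z+\theta\bar u}$.
We prove by induction from the boundary that every query $(S,c_0)$ of depth $t$
satisfies
\begin{align}
 |\hat r-r|&\le\Lambda\bar u\,\Psi(S)\,\xi_t,\label{eq:IHa}\\
 |\phi(\hat r)-\phi(r)|&\le\sqrt{g(S,c_0)}\,\Psi(S)\,\xi_t
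 \qquad\text{if $c_0$ is pinned}.\label{eq:IHb}
\end{align}
At the top query, \eqref{eq:IHa} gives
$|\hat r-r|\le\Lambda pD\e^{-\theta L}\le\e^{-\theta L}$, as required. At a
boundary query, both bounds follow from $\hat r,r\in[0,2u]$ and $\xi_t\ge1$.

Let $t\le L$, and put $B=\bar u\Psi(S)\xi_t$. Let $\hat\rho$ denote $\rho$
evaluated at the numbers $\hat r$. Let $R(\kappa)$ be the product of $\hat\rho$
along the path to $\kappa$. Each $\hat r$ is at most twice the charge of its
query, so $1\le R(\kappa)\le\e^{3s(\kappa)}$. Queries attached to $\kappa$
satisfy the induction hypothesis with $\xi_t\e^{\theta(1+s(\kappa))}$ in place of
$\xi_t$.

\subsubsection{Reduction to Regular Nodes}
From now on, terminal and regular nodes are those off the boundary, and $\hat y$
at such a node denotes the exact product $\prod_i(1-\hat r_i)$. We claim that
\begin{equation}\label{eq:reduce}
 r^*-r=\sum_{\kappa\ \mathrm{regular}}w(\kappa)R(\kappa)
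 \bigl(\hat y(\kappa)-y(\kappa)\bigr)+O(B/\Lambda).
\end{equation}
Subtract~\eqref{eq:rec1} from its approximate version, write
$\hat\rho\hat y-\rho y=\hat\rho(\hat y-y)+(\hat\rho-\rho)y$, and iterate down the
truncation. Besides the displayed sum, four kinds of terms arise.

\emph{Tolerances.} These contribute at most $N_L\zeta\e^{3(L+2)}\le B/\Lambda$.

\emph{Removal queries.} An expanded node contributes at most
$wR\sum_{\kappa'}\PP_\pi[\pi']\,|\hat\rho-\rho|(\kappa')\,y(\kappa')$. On each
edge, $|\hat\rho-\rho|\le2\sum|\hat r-r|$, summed over its removal queries.
By~\eqref{eq:IHa} and Lemmas~\ref{lem:structure} and~\ref{lem:edge},
\[
 |\hat\rho-\rho|(\kappa')\,y(\kappa')
 \le O(\Lambda)\,\xi_t\e^{\theta s(\kappa)}\,\Pi(\kappa)\cdot
 (\text{total charge on the edge}).
\]
At the root, the sum of these charges weighted by $\PP_\pi[\pi']$ is
$\PP_\sigma[\neg c_0]\cdot o(\eta)=o(\bar u)$. So the root contributes $o(B)$. At
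any other node, the weighted sum is at most
$\chi+\sum_i\eta\,\PP_\sigma[\neg b_i]\le2\chi$, by~\eqref{eq:ubar}. By
Lemma~\ref{lem:tail}, these nodes contribute
$O(\Lambda)\xi_t\sum\chi\omega=O(\Lambda B/\lambda)=O(B/\Lambda)$.

\emph{Boundary nodes.} Here $|\hat y-y|\le2\Pi(\kappa)$ and
$\xi_t\e^{\theta(1+s)}\ge D$. Since $\alpha\ge\eta=1/(D\tau)$, we get
$wR|\hat y-y|=O(\tau)\,\xi_t\alpha\omega$. By Lemma~\ref{lem:tail}, the total is
$o(B)$.

\emph{Terminal nodes that are not regular.} We have $|\+N|\le D(s+1)$, and both
$r_i$ and $\hat r_i$ are at least $0.9u_i-3Dp$. Change the factors
of~\eqref{eq:rec2} one at a time. By~\eqref{eq:IHa} and Lemma~\ref{lem:edge},
\[
 |\hat y-y|\le O(\Lambda)\,\xi_t\e^{\theta s}\,\Psi(\kappa)\,
 \bigl(U+30(s+1)\bigr)\,\e^{-0.9U+90(s+1)} .
\]
Since $U\ge K|\+M|/D$, it follows that
$wR|\hat y-y|\le O(\Lambda)\,\xi_t\,\omega\,\e^{(95-\lambda)s-U/4}$. Either
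$s>\theta^2$ or $U>\Lambda^{1/3}$, so the last exponential is at most
$\Lambda^{-2}$. By Lemma~\ref{lem:tail}, the total is $O(B/\Lambda)$. This
proves~\eqref{eq:reduce}.

\subsubsection{Contraction at a Regular Node}
A regular node has at most $D$ insertion queries, and their constraints are
pinned. View $\prod_i\sqrt{1-z_i}$, for $z_i\in I_i$, as a function of the
coordinates $\phi_i(z_i)$. Put $d=\sum_iz_i$. The definition of $I_i$ gives
$\bar u_i\le2z_i+5Dp$. The squared norm of the gradient is therefore at most
\[
 \frac{\e^{-d}\sum_i(z_i+\theta\bar u_i)}{(1-2\tau)^2}
 \le\frac{\e^{-d}\bigl((1+2\theta)d+150\theta\bigr)}{(1-2\tau)^2}
 \le\frac{1+412\theta}{\e}.
\]
Apply the mean value theorem and~\eqref{eq:IHb}. Using
$\Psi(S_i)\le\e^{2\theta}\Psi(S)$ and $s\le\theta^2$, we obtain
\begin{equation}\label{eq:leaf}
 R\,\bigl(\sqrt{\hat y}-\sqrt y\bigr)^2
 \le\e^{420\theta-1}g(\kappa)\,\Psi(S)^2\xi_t^2
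 \le(1-\delta/10)\,\beta\,g(\kappa)\,\Psi(S)^2\xi_t^2 .
\end{equation}

\subsubsection{Closing the Induction}
We have $|\hat y-y|\le2|\sqrt{\hat y}-\sqrt y|$. By~\eqref{eq:leaf} and
Lemma~\ref{lem:regular}, the sum in~\eqref{eq:reduce} is $O(\sqrt\Lambda)B$.
Projection onto $I$ does not increase the distance to $r$. This
proves~\eqref{eq:IHa} for large $\Lambda$.

Now let $c_0$ be pinned. With sums over regular nodes, put
\[
 \Sigma=\sum wRy,\qquad \hat\Sigma=\sum wR\hat y,\qquad r'=r+\hat\Sigma-\Sigma .
\]
Since $R\le1+4\theta^2$, Lemma~\ref{lem:regular} gives
$\Sigma\le r+7\theta^2\bar u$. Thus $z_0=r+\theta\bar u-\Sigma$ is nonnegative,
and
\begin{align*}
 |\phi(r')-\phi(r)|^2
 &=\Bigl(\sqrt{\hat\Sigma+z_0}-\sqrt{\Sigma+z_0}\Bigr)^2
 \le\Bigl(\sqrt{\hat\Sigma}-\sqrt\Sigma\Bigr)^2\\
 &\le\sum wR\bigl(\sqrt{\hat y}-\sqrt y\bigr)^2
 \le(1-\delta/10)\,g(S,c_0)\,\Psi(S)^2\xi_t^2 .
\end{align*}
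The second inequality is the triangle inequality in $\ell^2$. The third
uses~\eqref{eq:leaf} and Lemma~\ref{lem:regular}.

Let $r''$ be the projection of $r'$ onto $I$. It lies between $r$ and $r'$, so it
obeys the same bound. By~\eqref{eq:reduce}, $|\hat r-r''|=O(B/\Lambda)$. On $I$
the function $\phi$ is $(\theta\bar u)^{-1/2}$-Lipschitz, and
$\bar u\le g(S,c_0)$. Hence
\[
 |\phi(\hat r)-\phi(r)|
 \le\bigl(1-\delta/20+O(1/\Lambda)\bigr)\sqrt{g(S,c_0)}\,\Psi(S)\,\xi_t .
\]
This proves~\eqref{eq:IHb} for large $\Lambda$, and with it
Lemma~\ref{lem:decay}.\qed

\section{Deterministic Approximate Counting}

\subsection{Size of the Computation Tree}

\begin{lemma}\label{lem:size}
We have $N_L=q^{O(kDL)}$, and the computation tree can be built in time
$\poly(n)\,q^{O(kDL)}$.
\end{lemma}
\begin{proof}
Fix one expansion tree, an integer $\ell\ge1$, and a node with $s<\ell$. The path
to it violates at most $\ell$ constraints and removes at most
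$\ell/p\le\ell D^2$. Every variable it assigns belongs to a violated constraint
or to a neighbor of one, so there are at most $k(D+1)\ell$ such variables. A
constraint is marked at most $k$ times, so the path has $\ell\,\poly(D)$ edges.

The node is determined by the length of the path, the positions of the violated
constraints in the sequence of removals, and the sequence of assigned values.
Hence there are at most
\[
 \ell\,\poly(D)\cdot(\e D^2)^\ell\cdot q^{k(D+1)\ell}
\]
such nodes. Each has at most $\ell q^{O(kD)}$ children and attached queries. So,
for some $M=q^{O(kD)}$, a query has at most $M^\ell$ nodes and attached queries
whose depth exceeds its own by an amount in $[\ell,\ell+1)$. All depths are at
most $L+2$. Summing over compositions of integers up to $L+2$ gives
$N_L\le(2M)^{O(L)}$.

Every rule, charge and interval $I$ is determined by probabilities of events on
at most $k(D+1)$ variables. These are computed exactly by enumeration.
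\end{proof}

\subsection{Proof of Theorem~\ref{thm:count} (Deterministic Approximate Counting)}

Order the constraints as $c_1,\dots,c_m$ and let $\+C_i=\{c_1,\dots,c_i\}$. With
$r_i=r((\+C_i,\emptyset),c_i)$, we have $Z_\Phi=|\+Q|\prod_i(1-r_i)$. Take
\begin{equation}\label{eq:L}
 L=\lceil\theta^{-1}\log(30m/\eps)\rceil .
\end{equation}
For each $i$, build the computation tree of $((\+C_i,\emptyset),c_i)$. Set
$\hat r=u$ and $\hat y=0$ on the boundary. Evaluate the recursion upwards,
rounding each value to within $\zeta$ and then projecting each $\hat r$ onto its
interval. All values have magnitude $N_L\e^{O(L)}$, so the arithmetic takes time
$\poly(n)\,q^{O(kDL)}$.

The result is an approximate solution. By Lemma~\ref{lem:decay}, its top value
satisfies $|\hat r_i-r_i|\le\eps/(30m)$, and both numbers lie in $[0,2p]$. Thus
$\widehat Z=|\+Q|\prod_i(1-\hat r_i)$ satisfies
$|\log(\widehat Z/Z_\Phi)|\le\eps/15$. The time bound follows from
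Lemma~\ref{lem:size} and $m\le n(D+1)$.\qed

\section{Approximate Sampling}\label{sec:sample}

\subsection{Inserting One Constraint}

Let $\mu_{\+F}$ be the uniform distribution on the assignments satisfying $\+F$.

\begin{lemma}[Insertion]\label{lem:insert}
For all $i$ and $L$, there is a randomized map, running in time
$\poly(n)\,q^{O(kDL)}$, that takes $\mu_{\+C_{i-1}}$ to a distribution within
total variation distance $22\e^{-\theta L}$ of $\mu_{\+C_i}$.
\end{lemma}
\begin{proof}
\emph{The chain.}
We use the resampling chain of~\cite{JMP26}, with blocks supplied by the
computation tree of $((\+C_i,\emptyset),c_i)$. Index its terminal nodes off the
boundary by $j\ge1$. Let $\+U_j$ and $\pi_j$ belong to the $j$th node, and let
$\sigma_j$ be the assignment of its query. Let $V_j$ be the set of variables
assigned by $\pi_j$ and not by $\sigma_j$. No member of $\+U_j$ meets $V_j$. Put
$\+U_0=\+C_i$ and $V_0=\emptyset$.

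The path from the top query to node $j$ has $O(L)$ violations and removals of
total charge $O(L)$. So $\+U_j$ omits $O(L/p)$ members of $\+C_i$ and has
$O(DL)$ pinned members, and $\pi_j$ assigns $O(kDL)$ variables. By
Lemma~\ref{lem:apriori},
\[
 1\le\PP[\+U_j]/\PP[\+C_i]\le\e^{O(L)} .
\]
Inserting the pinned members of $\+U_j$ after the fresh ones, the same lemma
gives $\PP_{\pi_j}[\+U_j]\ge2^{-O(DL)}\PP[\+U_j]$. Hence
$\mu_{\+U_j}(\pi_j)\ge q^{-O(kDL)}$.

Give index $0$ weight $1$, and every other index the same weight
$\e^{-O(L)}/N_L$. Let $\nu(j,X)$ be the probability distribution proportional to
the weight of $j$ times $\one_{\+U_j}(X)$. With a suitable constant in the
weight,
\[
 \nu(0)\ge1-\e^{-\theta L},\qquad \nu(j)\ge q^{-O(kDL)} .
\]
One step of the chain $\mathsf P$ from $X$ draws $j$ from $\nu(\cdot\mid X)$ and
resamples $V_j$ uniformly. If $X$ satisfies no $\+U_j$, the chain stays at $X$.

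The operator $\mathsf Q_j$ that resamples $V_j$ is an orthogonal projection in
$L^2(\mu_{\+U_j})$, and
$\langle f,\mathsf Pf'\rangle_\nu=\sum_j\nu(j)\langle f,\mathsf Q_jf'\rangle_{\mu_{\+U_j}}$.
So $\mathsf P$ is reversible and positive semidefinite with respect to the
$X$-marginal of $\nu$. Our map runs $\mathsf P$ for $T$ steps.

\emph{Near-invariance.}
Fix any event $Y\subseteq\+Q$, and let $f=\mathsf P^T(1+\one_Y/10)$. This function
takes values in $[1,1.1]$. Since $x^{2T}(1-x)\le1/(2T+1)$ on $[0,1]$,
\[
 \sum_j\nu(j)\,\|f-\mathsf Q_jf\|^2_{\mu_{\+U_j}}
 =\langle f,(\mathrm{Id}-\mathsf P)f\rangle_\nu\le1/T .
\]
Therefore, for a suitable $T=q^{O(kDL)}$ and every $j\ge1$,
\begin{equation}\label{eq:invariant}
 \bigl|\EE_{\pi_j}[f\mid\+U_j]-\EE_{\sigma_j}[f\mid\+U_j]\bigr|
 =\bigl|\EE_{\pi_j}[f-\mathsf Q_jf\mid\+U_j]\bigr|
 \le\bigl(T\nu(j)\mu_{\+U_j}(\pi_j)\bigr)^{-1/2}\le\zeta .
\end{equation}

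\emph{An approximate solution.}
For every query and nonroot node, define
\[
 \hat r(S,c)=\frac{\EE_\sigma[f\one_{\neg c}\one_{\+F\setminus\{c\}}]}
 {\EE_\sigma[f\one_{\+F\setminus\{c\}}]},\qquad
 \hat y(\kappa)=\frac{\EE_\pi[f\one_{\+E(\kappa)}]}{\EE_\sigma[f\one_{\+U}]} .
\]
These are within a factor $1.1$ of $r$ and $y$. By Lemmas~\ref{lem:apriori}
and~\ref{lem:structure}, they meet the first two requirements of
Definition~\ref{def:approx}. They satisfy~\eqref{eq:rec1} exactly, at roots as
well, because~\eqref{eq:pointwise} holds pointwise. At a terminal node, $\hat y$
equals the right side of~\eqref{eq:rec2} times
$\EE_\pi[f\mid\+U]/\EE_\sigma[f\mid\+U]$. By~\eqref{eq:invariant}, the error
there is at most $\zeta$.

Lemma~\ref{lem:decay} thus applies. At the top query,
$1-\hat r=(1-r)\,\mu_{\+C_i}(f)/\mu_{\+C_{i-1}}(f)$, so
\[
 |\mu_{\+C_i}(f)-\mu_{\+C_{i-1}}(f)|\le2\e^{-\theta L}.
\]
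As $Y$ was arbitrary, $\mu_{\+C_{i-1}}\mathsf P^T$ and $\mu_{\+C_i}\mathsf P^T$
are within total variation distance $20\e^{-\theta L}$. Finally, $\mu_{\+C_i}$ is
within $\e^{-\theta L}$ of a stationary distribution of $\mathsf P$. It is
therefore within $2\e^{-\theta L}$ of $\mu_{\+C_i}\mathsf P^T$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sample} (Approximate Sampling)}

Choose $L$ by~\eqref{eq:L}. Start from a uniform assignment and apply the maps of
Lemma~\ref{lem:insert} for $i=1,\dots,m$. Randomized maps do not increase total
variation distance, so the final error is at most
$22m\e^{-\theta L}\le22\eps/30$. The remaining slack covers the simulation of
each random choice by a bounded number of fair bits. The total time is
$(nD/\eps)^{O(kD\log q)}$.\qed

\section{Conclusions and Open Problems}

Among CSPs with $k\le D^{1/5}$, approximate counting and sampling have their
threshold at $pD^2=4\e^2$ as $D\to\infty$. In this class no choice of predicates
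is harder, to first order, than the encoding of the hard-core model. Three
questions remain.
\begin{itemize}
\item Is the threshold $4\e^2$ at every width? We use the bound on $k$ so that
(T2) limits the number of pinned neighbors. When $k$ is comparable to $D$, every
two new constraints can share a variable of their own, and this step fails.
\item What is the threshold for small $D$? The constant $D_0(\delta)$ in our
proof is very large.
\item Can the randomized running times of~\cite{LWYZZ26} be attained under
Condition~\ref{cond:main}? Can the deterministic exponent be made independent of
the local parameters, as Yin and Zhang~\cite{YZ26} did for the hard-core model?
\end{itemize}

\end{document}
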